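\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{claim}{Claim}[section]
\newtheorem{con}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{A polylogarithmic condition on odd components\\ for the existence of a path-factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Egawa, Furuya and Ozeki proved that for $k\geq 3$, a graph $G$ has a $\{P_2,P_{2k+1}\}$-factor if, for every $X\subseteq V(G)$, at most $\frac{5}{6k^2}|X|$ components of $G-X$ have odd order less than $2k$. We raise the coefficient to $\varepsilon/\log^2k$, where $\varepsilon>0$ is an absolute constant. The main step is to prove that, for an absolute constant $C$, every $(C\log^2n)$-tough graph of order $n\geq 3$ is Hamiltonian; the best previous bound was of order $\sqrt n$. We also show that a coefficient independent of $k$ would follow from Chv\'atal's toughness conjecture, and would in turn imply that conjecture for graphs containing a clique of sufficiently large constant order.
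\end{abstract}

\section{Introduction}\label{sec-intro}

Graphs are finite and simple, apart from some auxiliary multigraphs, and logarithms are natural. Let $G$ be a graph. For $U\subseteq V(G)$, we write $G[U]$ for the subgraph induced by $U$, and $N_G(U)$ for the set of vertices outside $U$ with a neighbor in $U$. The number of components of $G$ is $c(G)$, and the number of those of order $j$ is $c_j(G)$. For $t>0$, the graph $G$ is \emph{$t$-tough} if $|X|\geq t\,c(G-X)$ whenever $c(G-X)\geq 2$. It is \emph{hypomatchable} if the deletion of any one vertex leaves a graph with a perfect matching. A \emph{linear forest} is a graph whose components are paths, and a \emph{$d$-factor} is a $d$-regular spanning subgraph. The path of order $n$ is $P_n$, and a \emph{$\{P_2,P_{2k+1}\}$-factor} is a spanning subgraph whose components are copies of $P_2$ or $P_{2k+1}$.

Akiyama, Avis and Era~\cite{AAE} showed that $G$ has a $\{P_2,P_3\}$-factor exactly when $c_1(G-X)\leq 2|X|$ for all $X\subseteq V(G)$. For $k\geq 2$, deciding whether a $\{P_2,P_{2k+1}\}$-factor exists is NP-complete~\cite{LP}, and Egawa and Furuya~\cite{EF1,EF2} looked for sufficient conditions in terms of small odd components. Set
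\[
\omega_k(G)=\sum_{0\leq j\leq k-1}c_{2j+1}(G).
\]
Let $\varepsilon_k$ be the supremum of the numbers $\varepsilon$ such that every graph $G$ with $\omega_k(G-X)\leq\varepsilon|X|$ for all $X\subseteq V(G)$ has a $\{P_2,P_{2k+1}\}$-factor. The results of \cite{EF1,EF2} give $\varepsilon_2\geq\frac43$ and $\varepsilon_3,\varepsilon_4\geq\frac23$, and it was conjectured in \cite{EF1} that the coefficient $\frac{4k+6}{8k+3}$ suffices for all $k\geq3$. The following theorem disproved this for large $k$. To our knowledge, it contains the best general bounds so far.

\begin{Thm}[Egawa, Furuya and Ozeki~\cite{EFO}]\label{ThmA}
We have $\varepsilon_k\geq\frac{5}{6k^2}$ for $k\geq3$, and $\varepsilon_k\leq\frac{32k+141}{72k-78}$ for $k\geq29$.
\end{Thm}

Our first result reduces the ratio between the two bounds from $O(k^2)$ to $O(\log^2k)$.

\begin{thm}\label{thm1}
There is an absolute constant $\varepsilon>0$ with the following property. If $k\geq3$ and a graph $G$ satisfies
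\[
\sum_{0\leq j\leq k-1}c_{2j+1}(G-X)\leq\frac{\varepsilon}{\log^2k}\,|X|\quad\text{for all }X\subseteq V(G),
\]
then $G$ has a $\{P_2,P_{2k+1}\}$-factor.
\end{thm}

When the order of $G$ is odd and only slightly larger than $2k+1$, such a factor contains a nearly spanning path. This brings in the following open conjecture.

\begin{con}[Chv\'atal~\cite{C}]\label{conj}
For some constant $t_0$, every $t_0$-tough graph of order at least three is Hamiltonian.
\end{con}

Bauer, Broersma and Veldman~\cite{BBV} showed that $t_0\geq\frac94$ is necessary. The theorem of Chv\'atal and Erd\H{o}s~\cite{CE} implies that toughness $\sqrt{n/2}$ suffices for graphs of order $n$, and asymptotically this has remained the best general bound (see \cite{CHS}). Recently, Segal and Verstraete~\cite{SV} found cycles of length $\Omega(n^{1/20})$ in $15$-tough graphs, and the following theorem was proved.

\begin{Thm}[Christoph, Hunter and Sudakov~\cite{CHS}]\label{ThmB}
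If $t/\log^3n\to\infty$, then every $t$-tough graph of order $n$ has a cycle of length $(1-o(1))n$.
\end{Thm}

We derive Theorem~\ref{thm1} from our second result, which gives a spanning cycle under a weaker hypothesis.

\begin{thm}\label{thm2}
There is an absolute constant $C$ such that every $(C\log^2n)$-tough graph of order $n\geq3$ is Hamiltonian.
\end{thm}

One would like to remove the factor $\log^2k$ from Theorem~\ref{thm1}. We do not decide whether this is possible. Our third result shows how close the question is to Conjecture~\ref{conj}.

\begin{thm}\label{thm3}
The following hold.
\begin{enumerate}
\item[\upshape(i)] If Conjecture~\ref{conj} is true with $t_0\geq2$, then $\varepsilon_k\geq\frac1{6t_0}$ for all $k\geq3$.
\item[\upshape(ii)] If $\inf_{k\geq3}\varepsilon_k>0$, then there is an integer $t_1\geq3$ such that every $t_1$-tough graph has a path missing at most $t_1$ vertices, and every $t_1$-tough graph with a clique of order $t_1$ is Hamiltonian.
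\end{enumerate}
\end{thm}

Section~\ref{sec-tree} provides a tool for choosing many disjoint objects at once. Section~\ref{sec-hub} introduces hubs, which are subgraphs able to merge the cycles of a $2$-factor, and finds small hubs throughout a tough graph. Theorems~\ref{thm2}, \ref{thm1} and \ref{thm3} are then proved in Sections~\ref{sec-pf2}, \ref{sec-pf1} and \ref{sec-pf3}, respectively.

Besides Hall's theorem, we need two standard facts. The first follows from Tutte's $1$-factor theorem by parity, and the second is Chernoff's bound.

\begin{fact}\label{fact1}
A graph $G$ of even order with $c(G-X)\leq|X|+1$ for all $X\subseteq V(G)$ has a perfect matching.
\end{fact}

\begin{fact}\label{fact2}
A binomial random variable with mean $\mu$ is at most $\mu/2$ with probability at most $e^{-\mu/8}$.
\end{fact}

\section{A sufficient condition for a conflict-free spanning tree}\label{sec-tree}

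Let $\Gamma$ be a finite multigraph with at least one vertex, in which each edge $e$ is given a nonempty set $\sigma(e)$, its \emph{support}. For $A\subseteq E(\Gamma)$, set $\sigma(A)=\bigcup_{e\in A}\sigma(e)$, and let $\Gamma_A$ be the spanning subgraph formed by the edges whose supports are disjoint from $\sigma(A)$. A set of edges is \emph{conflict-free} if their supports are pairwise disjoint.

The following proposition can be deduced from the work of Aharoni and Berger~\cite{AB} on matroids and simplicial complexes. We give a direct proof, adapting the alternating-tree argument of Haxell~\cite{H}. Related exchange arguments for tough graphs appear in \cite{S,W}.

\begin{prop}\label{prop-tree}
If $c(\Gamma_A)\leq1+\frac12|A|$ for all $A\subseteq E(\Gamma)$, then $\Gamma$ has a conflict-free spanning tree.
\end{prop}

\begin{proof}
We identify a set of edges with the spanning subgraph it forms. Suppose that the conclusion fails. Consider a conflict-free forest $T$ of maximum size together with a sequence $e_1,\dots,e_m$ $(m\geq0)$ of edges of $\Gamma$. Set
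\[
B_i=\{f\in T:\sigma(f)\cap\sigma(e_i)\neq\emptyset\},\qquad
A_i=\bigcup_{j\leq i}(\{e_j\}\cup B_j),\qquad
T_i=T-\bigcup_{j\leq i}B_j .
\]
We require that
\begin{enumerate}
\item[\bf(T1)] $\sigma(e_i)\cap\sigma(A_{i-1})=\emptyset$ for $1\leq i\leq m$;
\item[\bf(T2)] $e_i$ joins two different components of $T_{i-1}$ for $1\leq i\leq m$; and
\item[\bf(T3)] $B_i\neq\emptyset$ for $1\leq i<m$.
\end{enumerate}
By (T1), the sets $B_i$ are pairwise disjoint, and so $m\leq|T|+1$. Choose $T$ and the sequence so that $(|B_1|,\dots,|B_m|,\infty)$ is lexicographically smallest.

Suppose that $m=0$ or $B_m\neq\emptyset$, and let $b=\sum_i|B_i|$. Then $|A_m|\leq2b$, and hence $c(\Gamma_{A_m})\leq b+1$. Since $T$ is disconnected, $c(T_m)\geq b+2$. Thus some edge of $\Gamma_{A_m}$ joins two components of $T_m$. Appending it to the sequence gives a smaller vector, a contradiction.

Hence $m\geq1$ and $B_m=\emptyset$, so $e_m\notin T$ and $T+e_m$ is conflict-free. By the maximality of $T$, the endvertices of $e_m$ are joined by a path in $T$. By (T2), this path contains an edge $f\in B_i$ with $i<m$; take $i$ as small as possible. Then $T'=T-f+e_m$ is a conflict-free forest of maximum size. For $j<i$, the path lies in $T_j$, so the components of $T_j-f+e_m$ and of $T_j$ have the same vertex sets. By (T1), the sets associated with $T'$ and $e_1,\dots,e_i$ are $B_1,\dots,B_{i-1},B_i-\{f\}$. Therefore $T'$ and $e_1,\dots,e_i$ satisfy (T1)--(T3) and give a smaller vector, a contradiction.
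\end{proof}

\section{Hubs in tough graphs}\label{sec-hub}

We shall use the following theorem.

\begin{Thm}[Enomoto, Jackson, Katerinis and Saito~\cite{EJKS}]\label{ThmC}
Let $d\geq1$ be an integer. Every $d$-tough graph of order $n\geq d+1$ with $dn$ even has a $d$-factor.
\end{Thm}

In this section and the next, $K$ is a sufficiently large absolute constant, $G$ is a non-complete $t$-tough graph of order $n$, and $t$ is an even integer with $t\geq K\log^2n$. Since $G$ is not complete, $n\geq2t+2$; in particular, $n$ is large. By Theorem~\ref{ThmC}, we may fix a $t$-factor $F$ of $G$. Set
\[
\Lambda=\log n,\qquad \gamma=10^4\Lambda^2,\qquad s=401\Lambda^2,\qquad q=\lceil2\Lambda\rceil,
\]
and note that $2^q>n$.

In Subsection~\ref{sub-switch}, we construct hubs in subgraphs of large average degree. In Subsection~\ref{sub-part}, we partition $V(G)$ into parts which inherit the toughness of $G$. In Subsection~\ref{sub-link}, we find hubs and short connecting paths inside these parts.

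\subsection{Switches and hubs}\label{sub-switch}

A \emph{switch} is a pair $(W,W')$ of subgraphs with $V(W)=V(W')$ such that, for four distinct vertices $a,b,a',b'$, the graph $W$ is the disjoint union of an $a$--$b$ path and an $a'$--$b'$ path, while $W'$ is the disjoint union of an $a$--$a'$ path and a $b$--$b'$ path. A \emph{hub} is a linear forest $L$ without isolated vertices for which there are pairwise vertex-disjoint switches $(W_i,W_i')$ such that $W_i\subseteq L$ for all $i$ and $L\cup\bigcup_iW_i'$ is connected. The vertices of degree $1$ in $L$ are its \emph{ports}.

Two operations clearly produce hubs. We may extend a hub at a port by a path otherwise disjoint from it. We may also join ports of two disjoint hubs by a path otherwise disjoint from both.

\begin{lem}\label{lem-merge}
If $G$ has a hub $L$ and a $2$-factor containing $L$ in which every cycle meets $L$, then $G$ is Hamiltonian.
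\end{lem}

\begin{proof}
As long as some $W_i$ has its two paths on different cycles, replace $W_i$ by $W_i'$. This merges the two cycles into one and does not affect the other switches. At the end, each set $V(W_i)$ lies on a single cycle, and so does the vertex set of each component of $L$. Since $L\cup\bigcup_iW_i'$ is connected, all of $V(L)$ lies on one cycle. Every cycle still meets $V(L)$, so there is no other cycle.
\end{proof}

Our switches consist of an even cycle and paths joining pairs of its vertices. Such gadgets were used as comparators by Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP}; see also \cite{DMMPS,M}. We build them in an expanding subgraph, chosen in the same way as the $\alpha$-maximal graphs of Tomon~\cite{T}. Call a subgraph $H$ with at least one vertex \emph{rich} if each of its vertices is a port of some hub in $H$ with exactly ten ports and at most $400\Lambda^2$ vertices.

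\begin{lem}\label{lem-rich}
Every subgraph $G'$ of $G$ with $|E(G')|>3\gamma|V(G')|$ contains a rich subgraph.
\end{lem}

\begin{proof}
Let $\alpha=1/\Lambda$. Choose a subgraph $H$ of $G'$ maximizing $\theta=|E(H)|/|V(H)|^{1+\alpha}$, and write $h=|V(H)|$. Since $n^\alpha=e<3$, we have $\theta\geq\gamma$. Let $B\subseteq V(H)$ with $|B|=b\geq1$. The number of edges of $H$ meeting $B$ is at least $\theta h^{1+\alpha}-\theta(h-b)^{1+\alpha}\geq\theta bh^\alpha$, and at most $\theta|B\cup N_H(B)|^{1+\alpha}$. Hence $H$ has minimum degree at least $\gamma$, and
\begin{equation}\label{eq-exp}
|B\cup N_H(B)|\geq b\,(h/b)^{1/(\Lambda+1)}\geq b+\frac{b\log(h/b)}{2\Lambda}.
\end{equation}
Set $u=\log(3h/\gamma)$ and $\ell=20\Lambda\log(2u)$. Note that $1<u\leq\Lambda$.

\begin{claim}\label{cl-robust}
Let $Z\subseteq V(H)$ with $|Z|\leq400u\Lambda$. Then any two vertices of $H-Z$ are joined in $H-Z$ by a path of order at most $\ell$, and $H-Z$ has a cycle of even length $2g$ with $g\ell\leq60u\Lambda$.
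\end{claim}

\begin{proof}
The minimum degree of $H-Z$ is at least $0.96\gamma$. If $\gamma/3\leq b\leq h/2$, then concavity and $h=\gamma e^u/3\geq\gamma eu/3$ give
\[
b\log(h/b)\geq\min\Bigl\{\frac{\gamma u}3,\frac{h\log2}2\Bigr\}\geq\frac{\gamma u}4\geq4\Lambda|Z|.
\]
Fix a vertex of $H-Z$. Let $b_i$ be the order of the ball of radius $i$ around it in $H-Z$, and let $w_i=\log(h/b_i)$. Then $b_1\geq\gamma/3$ and $w_1\leq u$. If $i\geq1$ and $b_i\leq h/2$, then \eqref{eq-exp} yields
\[
b_{i+1}\geq b_i\Bigl(1+\frac{w_i}{4\Lambda}\Bigr)\geq b_ie^{w_i/(8\Lambda)},
\]
that is, $w_{i+1}\leq(1-\frac1{8\Lambda})w_i$. Consequently $b_i>h/2$ whenever $i>1+8\Lambda\log(2u)$. Any two such balls meet, which gives a path of order at most $5+16\Lambda\log(2u)\leq\ell$.

A maximum cut of $H-Z$ gives a bipartite subgraph of minimum degree at least $0.48\gamma\geq\gamma/3+1$. Let $2g$ be its girth. Then $h\geq(\gamma/3)^{g-1}$, so $g\leq2+u/\log(\gamma/3)$. Since $\log(2u)\leq\min\{u,\log(\gamma/3)\}$, we get $g\log(2u)\leq3u$, as required.
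\end{proof}

Consider a cycle $x_0x_1\cdots x_{2g-1}x_0$, with indices modulo $2g$. Add pairwise disjoint paths joining $x_i$ to $x_{-i}$ $(1\leq i\leq g-2)$ whose internal vertices are off the cycle. Each of the two perfect matchings of the cycle, together with these paths, forms two disjoint paths. One runs from $x_0$ through all the added paths to one of $x_{g-1},x_{g+1}$, and the other is the edge from $x_g$ to the remaining one of $x_{g-1},x_{g+1}$. The two matchings give $x_g$ different partners, so we obtain a switch.

Now let $v\in V(H)$, and start from the single vertex $v$. Four times in succession, take an even cycle on unused vertices, add paths to make a switch as above, and join $x_0$ by a further path to the part already built. This last path ends at $v$ in the first round, and at a port other than $v$ in later rounds. Each cycle and path is obtained from Claim~\ref{cl-robust}, where $Z$ consists of the vertices used so far other than the endvertices of the path sought. A round uses at most $(g-1)\ell+4\leq60u\Lambda$ new vertices, so $|Z|\leq400u\Lambda$ throughout. The result is a hub of order at most $400\Lambda^2$ with ten ports, one of which is $v$.
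\end{proof}

\subsection{A partition of the vertex set}\label{sub-part}

Christoph, Hunter and Sudakov~\cite{CHS} proved that random induced subgraphs of sufficiently tough graphs are tough. We need a version in which arbitrary vertices may be added to the random set. The proof uses their method of thinning and sprinkling.

\begin{lem}\label{lem-part}
There is an absolute constant $\eta\in(0,1)$, independent of $K$, such that $V(G)$ can be partitioned into $1600$ parts, each part $R$ satisfying the following with $\tau=\eta t$:
\begin{enumerate}
\item[\bf(P1)] every vertex of $G$ has at least $\tau$ neighbors in $R$ in the graph $F$;
\item[\bf(P2)] $c(G-X)\leq1+|X\cap R|/\tau$ for all $X\subseteq V(G)$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $p=1/1600$, $\beta=p^2/7200$ and $\eta=\beta/8$. Assign the vertices to the parts uniformly and independently. It suffices to show that a fixed part $R$ fails (P1) or (P2) with probability $o(1)$. Call $R$ \emph{typical} if every vertex has at least $pt/2$ $F$-neighbors in $R$. A typical set satisfies (P1), and by Fact~\ref{fact2}, $R$ is typical with probability at least $1-ne^{-pt/8}=1-o(1)$.

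Independently, put each vertex of $R$ into a set $A$, into a set $B$, or into neither, each with probability $\frac13$. For $j\geq1$, let $\mathcal E_j$ be the event that at most $tj/2$ vertices of $G$ have no neighbor in $A$, and that there is a set $I\subseteq V(G)$ of $j+1$ vertices lying in distinct components of $G[I\cup A\cup B]$.

\begin{claim}\label{cl-sprinkle}
We have $\Pr(\mathcal E_j)\leq e^{-\beta tj/2}$.
\end{claim}

\begin{proof}
Condition on a set $A$ satisfying the first requirement of $\mathcal E_j$, and fix a set $I$ of $j+1$ vertices. Let $W=A\cup I$ and $U=V(G)-(W\cup N_G(W))$, so that $|U|\leq tj/2$. For $0\leq i<q$, set $p_i=\frac p{15}(2^{-i/2}+\frac1q)$. Since $\sum_ip_i<p/3$, we may assume that $B$ contains independent random sets $B_0,\dots,B_{q-1}$, where $B_i$ includes each vertex outside $W$ independently with probability $p_i$.

We grow a set $W'\subseteq W\cup B$, starting with $W'=W$. Two vertices of $W$ are in the same \emph{class} if they lie in the same component of $G[W']$. Initially there are at most $2^qj$ classes. We run rounds $i=q-1,\dots,0$. Writing $m=2^ij$, round $i$ aims to reduce the number of classes from at most $2m$ to at most $m$ in at most $\lceil tm/4\rceil$ trials. Each trial examines at most two vertices for membership in $B_i$.

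Suppose that there are more than $m$ classes and that fewer than $tm/4$ trials have been made in this round. Let $Y\subseteq V(G)-W$ be the set of vertices examined in these trials. Then $|U\cup Y|<tm$, and hence $c(G-(U\cup Y))\leq m$. Thus a path in $G-(U\cup Y)$ joins two different classes. Label each vertex of this path with its own class if it is in $W$, and otherwise with the class of one of its neighbors in $W$. Two consecutive vertices $x,y$ receive different labels. The next trial examines $\{x,y\}-W$, and adds this set to $W'$ if it is contained in $B_i$. This happens with conditional probability at least $p_i^2$, and then the number of classes decreases.

The round fails only if $\lceil tm/4\rceil$ trials give fewer than $m$ successes. Since $K$ is large, $p_i^2t\geq8$. By Fact~\ref{fact2}, the round therefore fails with probability at most $\exp(-p_i^2tm/32)\leq e^{-\beta tj}$. If no round fails, at most $j$ classes remain, so two vertices of $I$ lie in one component of $G[W\cup B]$. Summing over $I$, we get $\Pr(\mathcal E_j)\leq n^{j+1}qe^{-\beta tj}\leq e^{-\beta tj/2}$.
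\end{proof}

Now condition on a typical $R$ for which some $X$ violates (P2). Let $j=c(G-X)-1$, so that $j\geq1$ and $|X\cap R|<\eta tj$. With probability at least $3^{-\eta tj}$, the set $A\cup B$ misses $X$. At most $4|X\cap R|/p\leq tj/2$ vertices have more than $pt/4$ $F$-neighbors in $X\cap R$. Every other vertex has at least $pt/4$ neighbors in $R-X$, and with probability at least $1-n(2/3)^{pt/4}\geq\frac12$, all these other vertices have a neighbor in $A-X$. The two events are independent, and together they imply $\mathcal E_j$: let $I$ contain one vertex of each component of $G-X$. Hence the probability that $R$ is typical and violates (P2) is at most
\[
\sum_{j\geq1}2\cdot3^{\eta tj}\Pr(\mathcal E_j)\leq2\sum_{j\geq1}e^{-\beta tj/4}=o(1).\qedhere
\]
\end{proof}

\subsection{Rooted hubs and links}\label{sub-link}

Fix a partition as in Lemma~\ref{lem-part}, and set $\kappa=4/\eta^2$. Since $\eta$ does not depend on $K$, the ratios $\gamma/\tau$ and $\kappa s/\tau$ may be assumed smaller than any prescribed positive absolute constant. For every part $R$,
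\begin{equation}\label{eq-ind}
|N_G(J)\cap R|\geq\tau|J|/2\quad\text{for every independent set $J$ of $G$}.
\end{equation}
Indeed, this follows from (P1) if $|J|=1$, and from (P2) with $X=N_G(J)$ if $|J|\geq2$.

A hub is \emph{rooted at $v$} if it has exactly ten ports, $v$ is one of them, and the neighbor of $v$ in the hub is not a port. For a part $R$ and a vertex $v\notin R$, a \emph{$(v,R)$-hub} is a hub of order at most $s$ which is rooted at $v$ and has all its other vertices in $R$. For $Y\subseteq V(G)$, a vertex $v\notin R$ is \emph{$(R,Y)$-blocked} if every $(v,R)$-hub meets $Y\cap R$.

\begin{lem}\label{lem-block}
For every part $R$ and every $Y\subseteq V(G)$, at most $\kappa|Y|$ vertices are $(R,Y)$-blocked.
\end{lem}

\begin{proof}
Let $Z$ be the set of vertices lying in a rich subgraph of $F[R-Y]$. For $i\geq0$, let $A_i$ be the set of vertices of $R-Y$ having no path of length at most $i$ to $Z$ in $F[R-Y]$. By Lemma~\ref{lem-rich}, $F[A_i]$ has at most $3\gamma|A_i|$ edges. Every $F$-neighbor in $R$ of a vertex of $A_{i+1}$ belongs to $A_i\cup Y$. Thus (P1) gives $\tau|A_{i+1}|\leq6\gamma|A_i|+t|Y|$, and so
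\[
|A_{i+1}|\leq|A_i|/2+|Y|/\eta .
\]
As $2^q>n$, it follows that $|A_q|<1+2|Y|/\eta$. Hence $|A_q|\leq3|Y|/\eta$, also when $Y=\emptyset$.

At most $t|A_q\cup Y|/\tau\leq\kappa|Y|$ vertices have $\tau$ or more $F$-neighbors in $A_q\cup Y$. By (P1), any other vertex $v\notin R$ has a neighbor $w\in R-(A_q\cup Y)$. Take a shortest path from $w$ to $Z$ in $F[R-Y]$. Its last vertex is a port of a hub contained in $F[Z]$ with ten ports and at most $400\Lambda^2$ vertices. Extending this hub along the path and the edge $wv$ gives a $(v,R)$-hub avoiding $Y\cap R$.
\end{proof}

For a part $Q$ and a set $P\subseteq V(G)$, a \emph{$(P,Q)$-link} is a path of length between $1$ and $65$ whose endvertices are in $P$ and whose internal vertices are in $Q-P$.

\begin{lem}\label{lem-link}
Let $Q$ be a part, and let $P\subseteq V(G)$ satisfy $|N_G(J)\cap P|\geq|J|/2$ for every independent set $J\subseteq Q-P$. Let $P_0\subseteq P$ and $Y\subseteq Q-P$. Let $H$ be the graph on $P-P_0$ in which two vertices are adjacent if they are joined by a $(P,Q)$-link avoiding $Y$. Then
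\[
c(H)\leq1+\frac{|Y|+|P_0|}{\tau}+\frac{|P_0|}8 .
\]
\end{lem}

\begin{proof}
Let $G'=G[(P\cup Q)-(P_0\cup Y)]$. By (P2), $c(G')\leq1+(|Y|+|P_0|)/\tau$. Each component of $H$ lies within one component of $G'$. Call it \emph{crowded} if that component of $G'$ contains another component of $H$. It suffices to show that the number $m$ of crowded components is at most $|P_0|/8$.

Measure distances in $G'$. Distinct components of $H$ are at distance at least $66$, because a shorter path between them would split into links. For each crowded component, choose one vertex at each of the distances $2,4,\dots,32$ from it. The $16m$ chosen vertices are at distance at least $2$ from one another and from $P-P_0$. Since $G'$ is an induced subgraph, they form an independent set $J\subseteq Q-P$ of $G$ with $N_G(J)\cap P\subseteq P_0$. Therefore $8m\leq|P_0|$.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{sec-pf2}

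Take $C=K+2$. Complete graphs of order at least three are Hamiltonian, and for $n\geq3$ there is an even integer $t$ between $K\log^2n$ and $C\log^2n$. So we may use the setting of Section~\ref{sec-hub}. We first construct a set $S$ which induces a tough subgraph and whose vertices are all ports of one hub. We then extend the hub to a spanning linear forest and close it into a $2$-factor by edges meeting $S$.

Name $25$ of the parts $Q_0,Q_1,\dots,Q_{24}$, and call the other $1575$ parts \emph{stores}. Each store will be used at most once, and we shall need $2+24+24\cdot64=1562$ of them. Set $V^*=Q_1\cup\dots\cup Q_{24}$. Let $I_0$ be a maximum independent set of $G[Q_0]$. For $i=1,\dots,24$ in turn, let $I_i$ be a maximum independent set of $G[V^*-\bigcup_{1\leq j<i}I_j]$. Set $U=I_1\cup\dots\cup I_{24}$. For $1\leq i\leq24$, comparing $I_i$ with $(I_i-N_G(J))\cup J$ shows that
\begin{equation}\label{eq-max}
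|N_G(J)\cap I_i|\geq|J|\quad\text{for every independent set }J\subseteq V^*-U.
\end{equation}
In the same way,
\begin{equation}\label{eq-max0}
|N_G(J)\cap I_0|\geq|J|\quad\text{for every independent set }J\subseteq Q_0-I_0.
\end{equation}

\begin{claim}\label{cl-nbr}
Let $Q$ and $R$ be distinct parts. Then we can choose, for each $x\in U\cup I_0$, a neighbor $x'\in Q$ of $x$ and an $(x',R)$-hub, so that these hubs are pairwise disjoint.
\end{claim}

\begin{proof}
Let $\Gamma$ have vertex set $U\cup I_0\cup\{*\}$, where $*$ is a new vertex. For each $x$ and each possible choice of $x'$ and its hub, add an edge between $x$ and $*$ whose support is the vertex set of the hub. Let $A\subseteq E(\Gamma)$ and $Y=\sigma(A)$, so that $|Y|\leq s|A|$. Suppose that exactly $m$ vertices of $U\cup I_0$ are isolated in $\Gamma_A$. At least $m/25$ of them form an independent set $J$ of $G$. Every vertex of $N_G(J)\cap Q$ lies in $Y$ or is $(R,Y)$-blocked. By \eqref{eq-ind} and Lemma~\ref{lem-block}, $\tau m/50\leq(\kappa+1)s|A|$. Thus $c(\Gamma_A)=1+m\leq1+|A|/2$, and Proposition~\ref{prop-tree} gives the required choice.
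\end{proof}

Apply Claim~\ref{cl-nbr} with two stores as $Q$ and $R$, and extend each hub by the edge $x'x$. This gives disjoint hubs rooted at the vertices of $U\cup I_0$.

Next, for each $1\leq i\leq24$, apply the claim with $Q=Q_i$ and a new store as $R$. We obtain distinct neighbors $x^{(i)}\in Q_i$ of the vertices $x\in U$, and hubs rooted at them. Set $D_i=I_i\cup\{x^{(i)}:x\in U\}$. By \eqref{eq-max}, every independent set $J\subseteq V^*$ satisfies
\begin{equation}\label{eq-dom}
|N_G(J)\cap D_i|\geq\max\{|J-U|,|J\cap U|\}\geq|J|/2 .
\end{equation}

\begin{claim}\label{cl-trees}
Let $1\leq i\leq24$, and let $R_1,\dots,R_{64}$ be new stores. Then $G$ has a tree $T_i$ of maximum degree at most $5$ with $D_i\subseteq V(T_i)\subseteq I_i\cup Q_i$, and pairwise disjoint hubs rooted at the vertices of $V(T_i)-D_i$ whose other vertices lie in $R_1\cup\dots\cup R_{64}$.
\end{claim}

\begin{proof}
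Define a multigraph $\Gamma$ on $D_i$ as follows. An edge between $x$ and $y$ consists of a $(D_i,Q_i)$-link $xv_1\cdots v_my$, two numbers $a,b\in\{1,\dots,5\}$, and a $(v_j,R_j)$-hub for each $1\leq j\leq m$. Its support consists of the pairs $(x,a)$ and $(y,b)$ and the vertices of these $m$ hubs.

Let $A\subseteq E(\Gamma)$ and $Z=\sigma(A)\cap V(G)$. Let $P_0$ be the set of $x\in D_i$ for which all five pairs $(x,a)$ lie in $\sigma(A)$. Let $Y$ be the set of vertices of $Q_i-D_i$ which lie in $Z$ or are $(R_j,Z)$-blocked for some $j$. Then $|P_0|\leq\frac25|A|$ and, by Lemma~\ref{lem-block},
\[
|Y|\leq(1+64\kappa)|Z|\leq64(1+64\kappa)s|A|.
\]
Every link avoiding $P_0\cup Y$ gives an edge of $\Gamma_A$. Hence \eqref{eq-dom} and Lemma~\ref{lem-link} yield
\[
c(\Gamma_A)\leq|P_0|+1+\frac{|Y|+|P_0|}\tau+\frac{|P_0|}8
\leq1+\frac9{20}|A|+\frac{|Y|+|P_0|}\tau\leq1+\frac{|A|}2 .
\]
By Proposition~\ref{prop-tree}, $\Gamma$ has a conflict-free spanning tree. Its links are internally disjoint, and at most five of them end at any one vertex. Together with $D_i$ they form the desired tree, and its edges supply the desired hubs.
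\end{proof}

Set $S=\bigcup_{1\leq i\leq24}V(T_i)$. Then $U\subseteq S\subseteq V^*$.

\begin{claim}\label{cl-tough}
For all $X\subseteq S$, we have $c(G[S]-X)\leq1+|X|/2$.
\end{claim}

\begin{proof}
Let $X_i=X\cap V(T_i)$. At most $1+4|X_i|$ components of $G[S]-X$ meet $T_i$. Choose one vertex from each of the others. These vertices form an independent set $J$ with $N_G(J)\cap D_i\subseteq X_i$, so $|J|\leq2|X_i|$ by \eqref{eq-dom}. Thus $c(G[S]-X)\leq1+6|X_i|$ for every $i$. Since $V(T_i)\subseteq I_i\cup Q_i$, no vertex lies in more than two of the $24$ trees. Hence $|X_i|\leq|X|/12$ for some $i$.
\end{proof}

\begin{claim}\label{cl-hub}
There is a hub $L$ with $V(L)\cap V^*=S$ such that every vertex of $S$ is a port whose neighbor in $L$ is not a port.
\end{claim}

\begin{proof}
Each vertex of $S\cup I_0$ is the root of at least one of the hubs constructed so far; keep exactly one for each vertex. All non-root vertices of these hubs lie in stores, and no store was used twice. So the hubs kept are pairwise disjoint. Let $P$ be the set of their ports outside $S$. Each hub has at least nine ports in $P$. Moreover, $P\cap Q_0=I_0$, and no hub meets $Q_0-P$.

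Let $\Gamma$ be the multigraph whose vertices are these hubs and whose edges are the $(P,Q_0)$-links between different hubs. The support of a link is its vertex set. For $A\subseteq E(\Gamma)$, let $P_0=\sigma(A)\cap P$ and $Y=\sigma(A)-P$. Then $|P_0|\leq2|A|$ and $|Y|\leq64|A|$. At most $\frac29|A|$ hubs have no port in $P-P_0$. By \eqref{eq-max0} and Lemma~\ref{lem-link},
\[
c(\Gamma_A)\leq\frac29|A|+1+\frac{66|A|}\tau+\frac{|A|}4\leq1+\frac{|A|}2 .
\]
Proposition~\ref{prop-tree} gives disjoint links joining the hubs in the pattern of a tree. The union of the hubs and these links is the desired hub.
\end{proof}

We now cover the remaining vertices. Regard every component of a linear forest as having two \emph{ends}, located at its endvertices; an isolated vertex carries two distinct ends.

Add all vertices outside $L$ to $L$ as isolated vertices. Then add edges of $G-V^*$ as long as the graph remains a linear forest, and call the result $L_1$. Consider any $m$ ends of $L_1$ outside $V^*$. Keeping one from each component represented, we get at least $m/2$ vertices, and they are independent by the maximality of $L_1$. By \eqref{eq-ind}, they have at least $\tau m/4\geq3m$ neighbors in $V^*$. By Hall's theorem, we can assign to each end $z$ outside $V^*$ a set $\Phi(z)$ of three of its neighbors in $V^*$, so that these sets are pairwise disjoint.

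For each such $z$ with $\Phi(z)\not\subseteq S$, add an edge from $z$ to a vertex of $\Phi(z)-S$. The latter vertices are distinct and isolated in $L_1$, so we still have a linear forest. Finally, add edges of $G[V^*-S]$ as long as the graph remains a linear forest, and call the result $L_2$. Every vertex of $S$ carries exactly one end of $L_2$, and every remaining end $z$ outside $V^*$ has $\Phi(z)\subseteq S$.

Let $G^*$ be the graph on the ends of $L_2$ in which two ends are adjacent if their vertices are adjacent in $G$ and at least one of them lies in $S$.

\begin{claim}\label{cl-pm}
The graph $G^*$ has a perfect matching.
\end{claim}

\begin{proof}
Let $X\subseteq V(G^*)$. By Claim~\ref{cl-tough}, at most $1+|X|/2$ components of $G^*-X$ meet $S$. Every other component is a single end whose neighbors in $S$ all lie in $X$. At most $|X|/3$ of these ends are outside $V^*$, since the sets $\Phi(z)$ are disjoint. Suppose that $m$ of them are in $V^*-S$. By the maximality of $L_2$, their vertices include an independent set $J$ with $|J|\geq m/2$. By \eqref{eq-max}, $|X|\geq|N_G(J)\cap U|\geq24|J|\geq12m$. Altogether,
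\[
c(G^*-X)\leq1+\Bigl(\frac12+\frac13+\frac1{12}\Bigr)|X|\leq1+|X| .
\]
Since $G^*$ has even order, Fact~\ref{fact1} applies.
\end{proof}

Add to $L_2$ the edges of $G$ corresponding to this matching. Each of them meets $S$, and each vertex of $S$ receives only one, so they are distinct. None is already in $L_2$, because the neighbor in $L$ of a vertex of $S$ carries no end. We therefore obtain a $2$-factor containing $L$. Each of its cycles uses an added edge, and hence meets $S\subseteq V(L)$. By Lemma~\ref{lem-merge}, $G$ is Hamiltonian. This proves Theorem~\ref{thm2}.\qed

\section{Proof of Theorem~\ref{thm1}}\label{sec-pf1}

The passage from Hamiltonian cycles to path-factors is made by the following proposition. Its hypothesis concerns only graphs of order at most $4k^2$, whereas $G$ may be arbitrarily large.

\begin{prop}\label{prop-transfer}
Let $k\geq3$ be an integer and let $t\geq2$. Suppose that every $t$-tough graph of order between $2k$ and $4k^2$ is Hamiltonian. If a graph $G$ satisfies $\omega_k(G-X)\leq\frac1{6t}|X|$ for all $X\subseteq V(G)$, then $G$ has a $\{P_2,P_{2k+1}\}$-factor.
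\end{prop}

Since $\log(4k^2)\leq4\log k$, Theorem~\ref{thm2} allows us to take $t=16C\log^2k$. Thus Theorem~\ref{thm1} follows with $\varepsilon=1/(96C)$.

As in \cite{EFO}, we reduce the problem to hypomatchable graphs by means of the next result.

\begin{Thm}[{Cornu\'ejols and Hartvigsen~\cite{CH}; see \cite[Proposition~2.1]{EFO}}]\label{ThmD}
If $G$ has no $\{P_2,P_{2k+1}\}$-factor, then for some $X'\subseteq V(G)$, more than $|X'|$ components of $G-X'$ are hypomatchable and have no $\{P_2,P_{2k+1}\}$-factor.
\end{Thm}

\begin{lem}\label{lem-hypo}
Let $k$ and $t$ be as in Proposition~\ref{prop-transfer}, and let $H$ be a hypomatchable graph with no $\{P_2,P_{2k+1}\}$-factor. Then $|X|+1\leq6t\,\omega_k(H-X)$ for some $X\subseteq V(H)$.
\end{lem}

\begin{proof}
Fix a vertex $v_0$ and a perfect matching $M$ of $H-v_0$. A set of vertices is \emph{closed} if it is a nonempty union of edges of $M$. If $B$ is closed and $|B|\geq2k$, then
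\begin{equation}\label{eq-nopath}
\text{no path of $H$ has vertex set $B\cup\{v_0\}$}.
\end{equation}
Indeed, such a path splits into one $P_{2k+1}$ and copies of $P_2$, and $M$ covers the rest of $H$.

A \emph{stem} of \emph{height} $a\geq0$ is a path $v_0x_1y_1\cdots x_ay_a$ with $x_iy_i\in M$ for all $i$. By \eqref{eq-nopath}, every stem has height less than $k$. Every vertex $v$ is the last vertex of a stem, as one sees from the symmetric difference of $M$ and a perfect matching of $H-v$. A stem \emph{reaches} a closed set $B$ if it avoids $B$ and its last vertex has a neighbor in $B$. A stem ending in $B$, cut just before its first vertex in $B$, is a stem reaching $B$.

For a closed set $B$, let $d(B)$ be $k$ minus the largest height of a stem reaching $B$, so that $1\leq d(B)\leq k$. For an arbitrary $B\subseteq V(H)$, let $h(B)$ be the maximum of $d(B')$ over all closed $B'\subseteq B$, or $0$ if there is no such set. Then $h$ is non-decreasing under inclusion. Let $\mu(B)$ be the number of vertices of $B$ not matched by $M$ to a vertex of $B$.

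\begin{claim}\label{cl-descend}
Let $B$ be a closed set with $|B|>2k$ such that $H[B]$ is $t$-tough. Then $|B|>4k^2$, and there is an edge $xy\in M$ in $H[B]$ with $h(B-\{x,y\})\leq h(B)-1$.
\end{claim}

\begin{proof}
Let $P$ be a stem of largest height reaching $B$. Let $x\in B$ be a neighbor of its last vertex, and let $xy\in M$. If $|B|\leq4k^2$, then $H[B]$ has a Hamiltonian path starting at $x$, and appending it to $P$ contradicts \eqref{eq-nopath}. So $|B|>4k^2$.

Let $B'\subseteq B-\{x,y\}$ be closed, and take $z\in B'$. Since $t\geq2$, Fact~\ref{fact1} gives a perfect matching of $H[B-\{x,z\}]$. Its symmetric difference with the restriction of $M$ to $B-\{x,y\}$ contains an alternating path from $y$ to $z$. This path extends $Pxy$ to a stem ending at $z$. Cutting the stem just before it enters $B'$, we get a stem which reaches $B'$ and is higher than $P$. Thus $d(B')\leq d(B)-1\leq h(B)-1$.
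\end{proof}

\begin{claim}\label{cl-shatter}
For every nonempty $B\subseteq V(H)$, there is $X\subseteq B$ such that $H[B-X]$ has $m\geq1$ components, all of odd order less than $2k$, and
\[
|X|\leq4t(m-1)+m+\mu(B)+\frac{h(B)|B|}{2k^2}.
\]
\end{claim}

\begin{proof}
We use induction on $|B|$. Suppose first that $H[B]$ is not $t$-tough. Then there is $Y\subseteq B$ such that $H[B-Y]$ has $r\geq2$ components and $|Y|<tr\leq2t(r-1)$. Their vertex sets $B_1,\dots,B_r$ satisfy $\sum_i\mu(B_i)\leq\mu(B)+|Y|$. Let $X$ be the union of $Y$ and the sets given by induction for $B_1,\dots,B_r$. With $m=c(H[B-X])$, we have
\[
|X|\leq2|Y|+4t(m-r)+m+\mu(B)+\frac{h(B)|B|}{2k^2},
\]
which gives the desired bound.

Now let $H[B]$ be $t$-tough, and in particular connected. If $|B|\leq2k$, take $X=\emptyset$ when $|B|$ is odd, and let $X$ consist of a leaf of a spanning tree of $H[B]$ when $|B|$ is even. Then $|X|\leq1=m$. So assume that $|B|>2k$.

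If $\mu(B)>0$, put a vertex counted by $\mu(B)$ into $X$ and apply induction to the rest of $B$; the value of $\mu$ drops by one. If $\mu(B)=0$, then $B$ is closed. Put the vertices $x,y$ of Claim~\ref{cl-descend} into $X$ and apply induction to $B-\{x,y\}$. The value of $\mu$ remains $0$, and the last term of the bound drops by at least $|B|/(2k^2)>2$.
\end{proof}

Apply Claim~\ref{cl-shatter} to $B=V(H)$. Here $m=\omega_k(H-X)$, $\mu(B)=1$, $h(B)\leq k$ and $|B|\leq|X|+2km$. Hence
\[
|X|\leq(4t+2)m-4t+1+\frac{|X|}{2k}.
\]
Since $k\geq3$ and $t\geq2$, this gives $\frac56(|X|+1)\leq(4t+2)m\leq5tm$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-transfer}]
Suppose that $G$ has no $\{P_2,P_{2k+1}\}$-factor. Take $X'$ and components $H_1,\dots,H_r$ with $r>|X'|$ as in Theorem~\ref{ThmD}. Let $X_i\subseteq V(H_i)$ be given by Lemma~\ref{lem-hypo}, and set $X=X'\cup X_1\cup\dots\cup X_r$. Then
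\[
|X|<\sum_{1\leq i\leq r}(|X_i|+1)\leq6t\sum_{1\leq i\leq r}\omega_k(H_i-X_i)\leq6t\,\omega_k(G-X),
\]
contrary to the hypothesis.
\end{proof}

\begin{remark}
We have not tried to optimize the constant in Theorem~\ref{thm1}, and it is very small. For moderate $k$, one can instead apply Proposition~\ref{prop-transfer} with $t=\sqrt2\,k$, which is allowed by the bound $\sqrt{n/2}$ quoted in Section~\ref{sec-intro}. This gives $\varepsilon_k\geq\frac1{9k}$, improving the lower bound of Theorem~\ref{ThmA} for every $k\geq8$.
\end{remark}

\section{Proof of Theorem~\ref{thm3}}\label{sec-pf3}

Part (i) is Proposition~\ref{prop-transfer} with $t=t_0$. For (ii), fix a positive integer $t$ with $1/t<\varepsilon_k$ for all $k\geq3$.

\begin{claim}\label{cl-long}
Every $(t+1)$-tough graph $G$ has a path missing at most $t+5$ vertices.
\end{claim}

\begin{proof}
By deleting at most one vertex, we obtain a $t$-tough graph $G'$ of odd order $n$. Let $k$ be the largest integer with $2k-1\leq n-t$. If $k\leq2$, then $|V(G)|\leq t+5$ and there is nothing to prove. Let $k\geq3$ and $X\subseteq V(G')$. If $G'-X$ is disconnected, then $\omega_k(G'-X)\leq|X|/t$ by toughness. If it is connected and $\omega_k(G'-X)=1$, then $|X|\geq n-(2k-1)\geq t$. So $\omega_k(G'-X)\leq|X|/t$ always holds, and $G'$ has a $\{P_2,P_{2k+1}\}$-factor. As $n$ is odd, the factor contains a path of order $2k+1>n-t$.
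\end{proof}

Set $t_1=2t+5$. The first assertion of (ii) follows from Claim~\ref{cl-long}. For the second, let $H$ be a $t_1$-tough graph with a clique $A$ of order $t_1$. We glue copies of $H$ in a way similar to the construction of \cite{BBV}. Take $t+8$ disjoint copies $H_i$ of $H$, with $A_i$ corresponding to $A$, and form $G$ by making $\bigcup_iA_i$ a clique.

Let $X\subseteq V(G)$. At most $|X\cap V(H_i)|/t_1$ components of $H_i-X$ avoid $A_i$. This follows from toughness if $H_i-X$ is disconnected; otherwise such a component exists only when $A_i\subseteq X$. Hence $c(G-X)\leq1+|X|/t_1$, and so $G$ is $(t+1)$-tough.

By Claim~\ref{cl-long}, some path of $G$ covers a copy $H_i$ completely and has neither endvertex in it. The path meets $H_i$ in disjoint subpaths which cover $H_i$ and have all their endvertices in $A_i$. Joining these subpaths cyclically by edges of the clique $A_i$ gives a Hamiltonian cycle of $H_i$. This proves Theorem~\ref{thm3}.\qed

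\begin{thebibliography}{99}

\bibitem{AB}
R.~Aharoni and E.~Berger, The intersection of a matroid and a simplicial complex, Trans. Amer. Math. Soc. \textbf{358} (2006), 4895--4917.

\bibitem{AAE}
J.~Akiyama, D.~Avis and H.~Era, On a $\{1,2\}$-factor of a graph, TRU Math. \textbf{16} (1980), 97--102.

\bibitem{BBV}
D.~Bauer, H.~J.~Broersma and H.~J.~Veldman, Not every $2$-tough graph is Hamiltonian, Discrete Appl. Math. \textbf{99} (2000), 317--321.

\bibitem{CHS}
M.~Christoph, Z.~Hunter and B.~Sudakov, Thinning and sprinkling: from robust sampling to almost Hamiltonicity, arXiv:2609.30165.

\bibitem{C}
V.~Chv\'atal, Tough graphs and Hamiltonian circuits, Discrete Math. \textbf{5} (1973), 215--228.

\bibitem{CE}
V.~Chv\'atal and P.~Erd\H{o}s, A note on Hamiltonian circuits, Discrete Math. \textbf{2} (1972), 111--113.

\bibitem{CH}
G.~Cornu\'ejols and D.~Hartvigsen, An extension of matching theory, J. Combin. Theory Ser. B \textbf{40} (1986), 285--296.

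\bibitem{DMMPS}
N.~Dragani\'c, R.~Montgomery, D.~Munh\'a Correia, A.~Pokrovskiy and B.~Sudakov, Hamiltonicity of expanders: optimal bounds and applications, arXiv:2402.06603.

\bibitem{EF1}
Y.~Egawa and M.~Furuya, The existence of a path-factor without small odd paths, Electron. J. Combin. \textbf{25} (2018), \#P1.40.

\bibitem{EF2}
Y.~Egawa and M.~Furuya, Path-factors involving paths of order seven and nine, arXiv:1507.07066.

\bibitem{EFO}
Y.~Egawa, M.~Furuya and K.~Ozeki, Sufficient conditions for the existence of a path-factor which are related to odd components, arXiv:1705.08592.

\bibitem{EJKS}
H.~Enomoto, B.~Jackson, P.~Katerinis and A.~Saito, Toughness and the existence of $k$-factors, J. Graph Theory \textbf{9} (1985), 87--95.

\bibitem{H}
P.~E.~Haxell, A condition for matchability in hypergraphs, Graphs Combin. \textbf{11} (1995), 245--248.

\bibitem{HMMP}
J.~Hyde, N.~Morrison, A.~M\"uyesser and M.~Pavez-Sign\'e, Spanning trees in pseudorandom graphs via sorting networks, arXiv:2311.03185.

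\bibitem{LP}
M.~Loebl and S.~Poljak, Efficient subgraph packing, J. Combin. Theory Ser. B \textbf{59} (1993), 106--121.

\bibitem{M}
A.~M\"uyesser, Hamiltonicity of mildly pseudorandom regular graphs, arXiv:2609.35766.

\bibitem{SV}
L.~Segal and J.~Verstraete, Polynomial length cycles in tough graphs, arXiv:2609.16398.

\bibitem{S}
S.~Shan, Chv\'atal's toughness conjecture for dense almost regular graphs, arXiv:2611.12519.

\bibitem{T}
I.~Tomon, Robust (rainbow) subdivisions and simplicial cycles, Advances in Combinatorics (2024).

\bibitem{W}
S.~Win, On a connection between the existence of $k$-trees and the toughness of a graph, Graphs Combin. \textbf{5} (1989), 201--205.

\end{thebibliography}

\end{document}
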